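\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{eulerlemma}[theorem]{Euler Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{sit}[theorem]{}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\def\K{{\mathbb K}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
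\def\ZZ{{\mathbb Z}}
\def\Ga{{\mathbb G}_{\rm a}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\cO{{\mathcal O}}
\def\cJ{{\mathcal J}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\cX{{\mathcal X}}
\def\cL{{\mathcal L}}

\begin{document}

\title[Automorphism groups of rigid varieties]{Automorphism groups of rigid affine varieties: the divisor at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Key words}: affine variety, automorphism group, rigid variety, locally nilpotent derivation, polar cylinder, valuation, multiplier ideal.}

\begin{abstract}
The boundary of a normal affine surface tells whether the additive group $\Ga$ acts on it, and governs its automorphisms. We ask how much of this remains true in higher dimensions. Let $Y$ be the complement of a smooth ample Cartier divisor $D$ in a normal projective variety $X$ of dimension $\ge3$, and let $C$ be the affine cone over $D$ polarized by the normal bundle. We show that if $C$ has no effective $\Ga$-action, then every automorphism of $Y$ extends to $X$, and $\Aut(Y)$ is finite unless $Y\cong C$. In the opposite direction, if $-K_X\equiv\lambda D$ with $\lambda\le2$, then an effective $\Ga$-action on $C$ gives rise to one on $Y$. So, in this range $\Aut(Y)$ is an algebraic group exactly when $Y$ is rigid, and this happens exactly when $D$ contains no polar cylinder.
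\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

We work over an algebraically closed field $\K$ of characteristic zero. A $\K$-domain is \textit{rigid} if it has no nonzero locally nilpotent derivation (LND, for short). An affine variety is rigid if its algebra of regular functions is, that is, if it carries no effective $\Ga$-action.

For a normal affine surface $Y$ with a minimal normal crossing completion $(X,D)$, Perepechko and Zaidenberg \cite{PZ} proved that rigidity is equivalent to each of the following properties: the identity component $\Aut^\circ(Y)$ is a torus; every automorphism is \textit{inner}, i.e., composed of isomorphisms, blowups at nodes of the boundary and their inverses; the dual graph of $D$ satisfies an explicit condition. The first equivalence was recently established in all dimensions by Perepechko \cite{Pe}. His theorem concerns neither the group of components nor the problem of recognizing rigid varieties. These are the subject of the other two equivalences, which lead to the following question.

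\begin{question}\label{ques}
Let $Y=X\setminus D$ be affine of arbitrary dimension. Which condition on $D$ forces all automorphisms of $Y$ to respect the completion? Does $D$ detect the rigidity of $Y$?
\end{question}

Little is known even for a smooth irreducible boundary. Automorphisms extend to $X$ if $D$ is not ruled. This goes back to Abhyankar's lemma, by which exceptional divisors over a smooth variety are ruled, see \cite{Ab}, \cite{MM} and \cite[Section 1]{CDP}. Cheltsov, Dubouloz and Park obtained the same conclusion for affine Fano varieties whose boundary has $\alpha$-invariant $\ge1$, see \cite[Theorem B]{CDP}. Neither result applies when $D$ is a cubic surface.

We call $(X,D)$ an \textit{ample pair} if $X$ is a normal projective variety of dimension $n\ge2$ and $D\subset X$ is an ample Cartier divisor which is a normal variety. We let
\[
Y=X\setminus D,\qquad L=\cO_X(D)|_D,\qquad S=\bigoplus_{d\ge0}H^0(D,L^d),
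\]
and we call $C=\Spec S$ the \textit{cone at infinity}. An \textit{$L$-polar cylinder} in $D$ is an open subset isomorphic to $Z\times\A^1$ whose complement is the support of an effective $\QQ$-divisor $\QQ$-linearly equivalent to $L$. By a theorem of Kishimoto, Prokhorov and Zaidenberg \cite{KPZ}, the cone $C$ over a normal polarized variety $(D,L)$ is rigid if and only if $D$ contains no $L$-polar cylinder. See \cite{CPPZ} for a survey. Our main result is as follows.

\begin{theorem}\label{intro-main}
Let $(X,D)$ be an ample pair with $D$ smooth. Consider the following conditions.
\begin{enumerate}
\item[(a)] $D$ contains no $L$-polar cylinder, that is, $C$ is rigid.
\item[(b)] $\Aut(Y)=\Aut(X,D)$.
\item[(c)] Either $\Aut(Y)$ is finite, or $Y\cong C$ and the grading torus $\Gm$ has finite index in $\Aut(Y)$.
\item[(d)] $Y$ is rigid.
\end{enumerate}
Then {\rm (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d)}. If $n\ge3$ and $-K_D\equiv rL$ for some $r\le1$, then all four conditions are equivalent.
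\end{theorem}

The example $Y=C$ shows that (a) is the weakest assumption on $(D,L)$ which guarantees (b) for every $X$. The numerical hypothesis holds, for instance, for a smooth member of $|-\frac12K_X|$ on a Fano manifold $X$. We do not know whether the implication (d)$\Rightarrow$(a) holds without it. It fails when $D$ is allowed to have a node, see Example \ref{exa:node}.

The implication (a)$\Rightarrow$(b) comes from a statement on arbitrary simple normal crossing (SNC) boundaries. It upgrades the ruling in Abhyankar's lemma to a $\Ga$-action. A divisorial valuation is called \textit{inner} if its divisor is a boundary component or appears after successive blowups of boundary strata.

\begin{theorem}\label{intro-inner}
Let $D$ be the support of an effective ample divisor on a projective variety $X$. Suppose that $X$ is smooth along $D$ and that $D$ is an SNC divisor. Let $w$ be a divisorial valuation with center in $D$. If the graded algebra $\gr_w\cO(X\setminus D)$ is rigid, then $w$ is inner.
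\end{theorem}

The implication (d)$\Rightarrow$(a) comes from a lifting theorem. Passing from an LND to its leading term is a standard tool, see \cite{ML} and \cite{Fr}. We show that this passage can be reversed: under the numerical hypothesis, the degree filtration of \textit{every} homogeneous LND of $S$ is induced by an LND of $\cO(Y)$, see Theorem \ref{thm:lifting}. The closest earlier result is \cite[Theorem C]{CDP}, where cylinders are constructed in the complements of cylindrical del Pezzo hypersurfaces.

In dimension three we obtain the following consequences.

\begin{corollary}\label{intro-threefolds}$\,$
\begin{enumerate}
\item[(a)] Let $D$ be a smooth surface in a smooth projective threefold $X$ of Picard number one. If $D$ is a del Pezzo surface of degree $\ge4$, then $\Aut(X\setminus D)$ is infinite-dimensional. Otherwise this group is finite and equals $\Aut(X,D)$.
\item[(b)] Let $D$ be a del Pezzo surface of degree $1$, $2$ or $3$ with at worst Du Val singularities, anticanonically embedded in $\PP=\PP(1,1,2,3)$, $\PP(1,1,1,2)$ or $\PP^3$, respectively. Then $\Aut(\PP\setminus D)=\Aut(\PP,D)$ if and only if $D$ contains no $(-K_D)$-polar cylinder.
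\end{enumerate}
\end{corollary}

Special cases of (a) are Gizatullin's conjecture on the complement of a smooth cubic surface in $\PP^3$, see \cite{FR}, and \cite[Conjecture 1.1]{CDP} on affine cubic threefolds. The `only if' part of (b) is \cite[Corollary 4.10]{CDP}. Towards the `if' part, Park \cite{Pa} proved the absence of $\Ga$-actions.

Section \ref{sec:val} is devoted to Theorem \ref{intro-inner}. We apply it to the extension of isomorphisms in Section \ref{sec:ext}. The lifting theorem occupies Section \ref{sec:lift}. Theorem \ref{intro-main}, Corollary \ref{intro-threefolds} and some examples are treated in Section \ref{sec:main}. In the Appendix we show that, in the Matsusaka--Mumford theorem on polarized families, it suffices to exclude polar cylinders instead of rulings.

The proof of Theorem \ref{intro-main} runs as follows.
\begin{itemize}
\item If a valuation $w$ is not inner, then some local logarithmic vector field strictly decreases $w$. Its leading term is a derivation of negative degree of a non-negatively graded ring, hence an LND, see Lemma \ref{lem:log}. A related mechanism, for curves in $\Aut(Y)$, appears in the pole lemma of \cite{Pe}.
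\item Since the boundary is ample, this LND can be made global.
\item An automorphism of $Y$ sends $\ord_D$ to a valuation with the same graded algebra. If this algebra is rigid, then the new valuation is inner, and so equals $\ord_D$.
\item Conversely, a homogeneous LND on $C$ defines a valuation at infinity. We transplant it to $X$ using one local chart.
\item The Euler field of $C$ exists on $X$ only locally. Nadel's vanishing theorem shows that its effect on any given regular function is well approximated by a regular function, see Euler Lemma \ref{lem:euler}. Here we use that $r\le1$.
\item This allows us to lift functions from $C$ to $Y$ without changing their valuation. A dimension count then produces a cylinder in $Y$ and an LND.
\end{itemize}

\section{Valuations and vector fields}\label{sec:val}

\subsection{Leading terms}

\begin{sit}\label{sit:lnd}
We recall some standard facts, see \cite[Chapter 1]{Fr}. Let $\partial\ne0$ be an LND of a $\K$-domain $R$. Then $\partial$ annihilates the units, and $h\partial$ is an LND for every $h\in\ker\partial$. Setting $\deg_\partial f=\max\{j\mid\partial^jf\ne0\}$, the function $-\deg_\partial$ extends to a valuation of $\Frac R$. If $\deg_\partial\tau=1$ and $h=\partial\tau$, then $R_h=(\ker\partial)_h[\tau]$.

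Suppose that $R$ is finitely generated. Then $\partial$ extends to an LND of the normalization of $R$, and if $R$ is graded, then it also has a nonzero homogeneous LND. Clearing denominators one sees that any localization of a finitely generated rigid domain is rigid.
\end{sit}

\begin{definition}
Let $F$ be the function field of a variety of dimension $n$. A \textit{divisorial valuation} of $F$ is one of the form $w=\ord_E$, where $E$ is a prime divisor on a normal model of $F$. For a subalgebra $R\subset F$ we let
\[
\gr_wR=\bigoplus_{j\in\ZZ}\{f\in R\mid w(f)\ge j\}/\{f\in R\mid w(f)>j\}.
\]
This is a graded subdomain of $\gr_wF$. The class of $f\ne0$ in degree $w(f)$ is its \textit{leading form} $\bar f$. Leading forms are multiplicative. Hence $\gr_w(\Sigma^{-1}R)=\bar\Sigma^{-1}\gr_wR$ for every multiplicative set $\Sigma\subset R\setminus\{0\}$.
\end{definition}

\begin{sit}\label{sit:leading}
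Choose local coordinates $t_1,\ldots,t_n$ at a general point of $E$ with $E=\{t_1=0\}$. Let $\eta_1=t_1\partial/\partial t_1$ and $\eta_j=\partial/\partial t_j$ for $j\ge2$. Then $w(\eta_jf)\ge w(f)$ for all $f\in F$. For a nonzero derivation $\xi=\sum c_j\eta_j$ of $F$ we set
\[
w(\xi):=\min_{f\ne0}\big(w(\xi f)-w(f)\big)=\min_jw(c_j).
\]
The equality is seen by taking $f=t_j$.

The \textit{leading term} $\bar\xi$ sends $\bar f$ to the class of $\xi f$ in degree $w(f)+w(\xi)$. It is a nonzero homogeneous derivation of $\gr_wF$ of degree $w(\xi)$, and $\overline{h\xi}=\bar h\bar\xi$. If $\xi(R)\subset R$, then $\bar\xi$ preserves $\gr_wR$. If, moreover, $F$ is finite over $\Frac R$, then $\gr_wF$ is algebraic over $\gr_wR$, and so $\bar\xi$ is nonzero on $\gr_wR$.
\end{sit}

\subsection{Logarithmic vector fields}

Let $D$ be a reduced divisor on a variety $X$. Let $w$ be a divisorial valuation whose center on $X$ is a (not necessarily closed) point $z$. We assume that $X$ is smooth at $z$ and that $D$ is SNC at $z$, where the case $z\notin D$ is allowed. A germ of a vector field at $z$ is \textit{logarithmic} if it preserves the ideal of $D$.

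\begin{nota}\label{nota:discr}
We let $a(w)\ge0$ be the log discrepancy of $w$ with respect to $(X,D)$. It vanishes if and only if $w$ is inner, if and only if $z$ is the generic point of a stratum of $D$ and $w$ is monomial in the equations of the components through $z$; see \cite[Section 2.3 and Lemma 2.45]{KM} and \cite[Section 5]{JM}. In particular, if $D$ is smooth at $z$ and $a(w)=0$, then $w$ is the order along a component of $D$.
\end{nota}

\begin{lemma}\label{lem:log}
Let $x$ be a local equation of $D$ at $z$.
\begin{enumerate}
\item[(a)] Every nonzero logarithmic vector field $\xi$ at $z$ satisfies $w(\xi)\ge-a(w)$.
\item[(b)] If $a(w)>0$, then $w(\xi)<0$ for some logarithmic vector field $\xi$ at $z$.
\item[(c)] For $\xi$ as in {\rm (b)}, $\bar\xi$ is a nonzero LND of $\gr_w\big(\cO_{X,z}[1/x]\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \'etale coordinates $x_1,\ldots,x_n$ near $z$ with $D=\{x_1\cdots x_s=0\}$. Let $\omega_i=dx_i/x_i$ for $i\le s$ and $\omega_i=dx_i$ for $i>s$. The dual basis $\xi_1,\ldots,\xi_n$ is a basis of the module of logarithmic vector fields. The entries of the matrix $M=(\omega_i(\eta_j))$ have non-negative values, and $w(\det M)=a(w)$ by the definition of log discrepancy. The coordinates of the $\xi_i$ in the basis $\eta_1,\ldots,\eta_n$ are the entries of $M^{-1}$. By Cramer's rule their values are $\ge-a(w)$, which gives (a). If $a(w)>0$, then $w(\det M^{-1})<0$, so some entry has a negative value. This gives (b).

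The ring $\gr_w\cO_{X,z}$ is non-negatively graded, and $\bar\xi$ is a derivation of negative degree of this ring. Hence it is locally nilpotent. Since $w(\xi x)\ge w(x)>w(x)+w(\xi)$, we have $\bar\xi(\bar x)=0$. So $\bar\xi$ remains locally nilpotent after inverting $\bar x$.
\end{proof}

\subsection{Rigid valuations are inner}

\begin{lemma}\label{lem:local}
Let $H$ be an effective ample Cartier divisor with support $D$ on a projective variety $X$, and let $A=\cO(X\setminus D)$. Let $x$ be a local equation of $H$ at a point $z\in D$. Then $\cO_{X,z}[1/x]=\Sigma^{-1}A$, where $\Sigma$ consists of those $h\in A$ for which $hx^d$ is a unit of $\cO_{X,z}$ for some $d\ge0$.
\end{lemma}

\begin{proof}
The inclusion $\supset$ is clear. By ampleness, the sets where a section $h\in H^0(X,\cO_X(dH))\subset A$ does not vanish form a basis of the topology of $X$. Hence every element of $\cO_{X,z}[1/x]$ is regular on $\Spec A_h$ for some such section with $h(z)\ne0$. This $h$ belongs to $\Sigma$.
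\end{proof}

The next statement includes Theorem \ref{intro-inner}. Notice that $\gr_wA$ need not be finitely generated.

\begin{theorem}\label{thm:inner}
In the setup of Lemma \ref{lem:local}, let $w$ be a divisorial valuation with center $z\in D$. Suppose that $X$ is smooth at $z$, that $D$ is SNC at $z$, and that $a(w)>0$. Then $\gr_wA$ has a nonzero homogeneous LND.
\end{theorem}

\begin{proof}
Take $\xi$ as in Lemma \ref{lem:log}(b). It preserves $\Sigma^{-1}A$. Since $A$ is finitely generated, $h\xi(A)\subset A$ for some $h\in\Sigma$. By Lemma \ref{lem:log}(c), $\bar\xi$ is an LND of $\gr_w(\Sigma^{-1}A)$, so it annihilates the unit $\bar h$. Hence $\overline{h\xi}=\bar h\bar\xi$ is locally nilpotent. It restricts to a nonzero derivation of $\gr_wA$, see \ref{sit:leading}.
\end{proof}

\section{Extension of isomorphisms}\label{sec:ext}

\subsection{The cone at infinity}

\begin{nota}\label{nota:pair}
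For an ample pair $(X,D)$ we let $A=\cO(Y)$, $v=\ord_D$,
\[
A_{\le d}=H^0(X,\cO_X(dD))=\{f\in A\mid v(f)\ge-d\},\qquad G=\gr_vA=\bigoplus_{d\ge0}G_d,
\]
where $G_d=A_{\le d}/A_{\le d-1}$. Then $X=\Proj\bigoplus_dA_{\le d}$, so the completion is determined by $v$. The algebra $G$ is a finitely generated graded subalgebra of $S$. By Serre's vanishing theorem, $G_d=S_d$ for $d\gg0$.
\end{nota}

\begin{lemma}\label{lem:GS}
The algebra $G$ is rigid if and only if $S$ is. For every nonzero homogeneous LND $\partial$ of $S$ there is a homogeneous $h\in\ker\partial\setminus\{0\}$ such that $h\partial$ has non-negative degree and $hS\subset G$.
\end{lemma}

\begin{proof}
Since $S$ is the normalization of $G$, every LND of $G$ extends to $S$. The kernel of $\partial$ is graded and has transcendence degree $n-1\ge1$. So it contains homogeneous elements of arbitrarily large degree. Any such $h$ of large enough degree will do, and then $h\partial$ is a nonzero LND of $G$.
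\end{proof}

\subsection{Smooth boundaries}

\begin{theorem}\label{thm:ext}
Let $(X,D)$ and $(X',D')$ be ample pairs. Suppose that $D$ is smooth and that the cone at infinity of $(X',D')$ is rigid. Then every isomorphism $X\setminus D\to X'\setminus D'$ extends to an isomorphism $X\to X'$.
\end{theorem}

\begin{proof}
Identify the two complements with $Y$, and let $w=\ord_{D'}$. This valuation is negative on the non-constant elements of $A$, so its center on $X$ lies in $D$. The algebra $\gr_wA$ is rigid by Lemma \ref{lem:GS}. Since $D$ is a smooth Cartier divisor, $X$ is smooth along $D$. By Theorem \ref{thm:inner} we have $a(w)=0$. Hence $w=v$, see Notation \ref{nota:discr}. So the two completions coincide, see Notation \ref{nota:pair}.
\end{proof}

\begin{proposition}\label{prop:torus}
Let $(X,D)$ be an ample pair with $D$ smooth and $Y$ rigid. If a nontrivial torus $T$ acts effectively on $Y$, then $Y\cong C$ and $T$ is the grading torus $\Gm$.
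\end{proposition}

\begin{proof}
A primitive one-parameter subgroup $\lambda$ of $T$ defines a $\ZZ$-grading of $A$. Replacing $\lambda$ by its inverse if necessary, we may assume that some positive degree occurs. Let $w=-\deg$. We have $\K(Y)=F_0(t)$, where $F_0$ is the field of $\lambda$-invariants and $t$ is homogeneous of degree $1$. Thus $w$ is the order along $t=\infty$, a divisorial valuation. Its center lies in $D$, and $\gr_wA\cong A$ is rigid. As before, $w=v$. So $A\cong G$ as graded algebras, and $G=S$ because $A$ is normal.

Finally, $\langle\lambda,\chi\rangle=-v(f)$ for every $T$-eigenvector $f\in A$ of weight $\chi$. Hence $\lambda$ is unique up to inversion, and $\dim T=1$.
\end{proof}

\subsection{Du Val boundaries}

\begin{theorem}\label{thm:duval}
Theorem \ref{thm:ext} remains true if, instead of the smoothness of $D$, we assume that $n=3$, that $X$ is smooth along $D$ and that $D$ has at worst Du Val singularities.
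\end{theorem}

\begin{proof}
Let $w=\ord_{D'}$ and $G'=\gr_wA$. If $D$ is smooth at the center of $w$, then the previous proof applies. Suppose that the center is a singular point $P$ of $D$.

In suitable formal coordinates $z_1,z_2,z_3$ at $P$, the surface $D$ is given by a polynomial
\[
f=z_3^e+p(z_1,z_2),\qquad e\ge2,
\]
which is weighted homogeneous, of degree $\ell$ say, for positive integer weights $a_1,a_2,a_3$ with $a_1<a_3$. For type $A_k$ take $f=z_3^{k+1}+z_1z_2$ with weights $(1,2k+1,2)$. For types $D$ and $E$ take the usual equations with $e=2$. Divisorial valuations centered at $P$ and their graded algebras depend only on the completed local ring, cf. \cite[Section 3]{JM}. So we may regard $w$ as a divisorial valuation of $\K(z_1,z_2,z_3)$ centered at the origin. By Lemma \ref{lem:local} the ring
\[
R=\big(\gr_w\K[z_1,z_2,z_3]\big)[1/\bar f]
\]
is a homogeneous localization of $G'$. In particular, $R$ is rigid, see \ref{sit:lnd}.

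\smallskip

\noindent{\bf Claim 1.} \textit{There is no graded $\K$-algebra homomorphism $\chi\colon R\to\K[T^{\pm1}]$ with $\deg T\ge2$.}

\smallskip

Indeed, the homogeneous prime ideal $G'\cap\ker\chi$ would contain $G'_d$ for every $d$ not divisible by $\deg T$. For large $d$ the sections in $G'_d$ have no common zero on $D'=\Proj G'$. So this ideal would contain all elements of nonzero degree. But some of them are invertible in $R$, a contradiction.

\smallskip

Choose $i$ for which $\alpha=w(z_i)/a_i$ is minimal. Set $z_i=t^{a_i}$ and $z_j=t^{a_j}u_j$ for $j\ne i$. The group $\mu_{a_i}$ acts on $\K[t,u]$, and the ring of invariants of $\K[t^{\pm1},u]$ is $\K[z_1,z_2,z_3][1/z_i]$. We have $f=t^\ell f_1(u)$, and the curve $f_1=0$ is smooth by Euler's identity. So $\Delta=\{tf_1=0\}$ is an invariant SNC divisor in $\Spec\K[t,u]$. Let $w'$ be an extension of $w$ to $\K(t,u)$. It is a positive multiple of a divisorial valuation. It is non-negative on $\K[t,u]$, and $w'(t)=\alpha>0$.

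\smallskip

\noindent{\bf Claim 2.} \textit{The valuation $w'$ is inner with respect to $\Delta$.}

\smallskip

Otherwise, by Lemma \ref{lem:log}(b), some polynomial vector field $\xi$ logarithmic along $\Delta$ has $w'(\xi)<0$. Replacing $\xi$ by one of its $\mu_{a_i}$-eigencomponents, we may assume that it is an eigenvector. For a suitable large $N$, the derivation $t^N\xi$ is invariant and preserves $\K[z_1,z_2,z_3]$. By Lemma \ref{lem:log}(c), $\bar\xi$ is an LND of a ring in which $\bar t$ and $\bar f$ are units. So $\bar t^N\bar\xi$ induces an LND of $R$, which is nonzero by \ref{sit:leading}. This contradicts the rigidity of $R$.

\smallskip

Thus $w'$ is monomial in $t$ and $f_1$, with weights $\alpha>0$ and $\beta=w'(f_1)\ge0$.

If $\beta=0$, then $w$ is a multiple of the weighted order, and $R=\K[z_1,z_2,z_3][1/f]$. Define $\chi$ by $z_1,z_2\mapsto0$ and $z_3\mapsto T$. Here $\deg T=w(z_3)>w(z_1)\ge1$, contrary to Claim 1.

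Let $\beta>0$. Fix a graded complement of the prime ideal $(f)$ in $\K[z_1,z_2,z_3]$. Every polynomial is uniquely a sum $\sum g_{kj}f^j$ with $g_{kj}$ of weighted degree $k$ in this complement. At the center of $w'$, a nonzero term $g_{kj}f^j$ is a unit times $t^{k+\ell j}f_1^j$, and these monomials are pairwise distinct. So the value of the sum is the least value of its terms. Hence $R$ is the Laurent polynomial ring in $\bar f$ over $\K[z_1,z_2,z_3]/(f)$. Define $\chi$ by $z_1,z_2,z_3\mapsto0$ and $\bar f\mapsto T$. Here $\deg T=w(f)\ge2$, again contrary to Claim 1.
\end{proof}

\section{The Euler Lemma and lifting of $\Ga$-actions}\label{sec:lift}

In this section $(X,D)$ is an ample pair of dimension $n\ge3$, the divisor $D$ is smooth, and $-K_D\equiv rL$ with $0<r\le1$. We use Notation \ref{nota:pair}. Since $D$ is a Fano manifold, we can fix an integer $q>0$ with $qr\in\ZZ$ and $-qK_D\sim qrL$.

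\subsection{The Euler Lemma}

\begin{lemma}\label{lem:canonical}
We have $-qK_X\sim q(1+r)D$. In particular, $K_X$ is $\QQ$-Cartier.
\end{lemma}

\begin{proof}
The reflexive sheaf $\cM=\cO_X(qK_X+q(1+r)D)$ is invertible near $D$ and trivial on $D$. It has depth $\ge2$ at closed points. Hence $H^1(X,\cM(-jD))=0$ for $j\gg0$ by the Enriques--Severi--Zariski lemma \cite[Exp.~XII, Section~1]{SGA2}. Since $\dim D\ge2$, Kodaira's theorem gives $H^1(D,L^{-j})=0$ for $j\ge1$. By descending induction, $H^1(X,\cM(-D))=0$. So a nowhere vanishing section of $\cM|_D$ extends to $X$. The zero divisor of the extension is disjoint from the ample divisor $D$, hence is empty.
\end{proof}

\begin{definition}\label{def:euler}
A \textit{chart} is a smooth affine open subset $U\subset X$ with \'etale coordinates $x,y_1,\ldots,y_{n-1}$ such that $D\cap U=\{x=0\}$. Its \textit{Euler field} is $\theta=-x\,\partial/\partial x$.
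\end{definition}

The field $\theta$ vanishes along $D$ and acts by $-1$ on the conormal sheaf of $D$. Hence, on the intersection of two charts, the difference of their Euler fields has the form $x\xi$, where $\xi$ is logarithmic.

\begin{sit}\label{sit:nadel}
We need two facts on the multiplier ideal $\cJ(\Delta)\subset\cO_X$ of an effective $\QQ$-Cartier $\QQ$-divisor $\Delta$, see \cite[Chapter 9]{La}.
\begin{enumerate}
\item[(i)] A regular function $\varphi$ on a smooth open subset of $X$ is a section of $\cJ(\Delta)$ if and only if $w(\varphi)+a(w)+w(D)>w(\Delta)$ for all divisorial valuations $w$ centered in this subset. Here $a(w)+w(D)>0$ is the log discrepancy of $w$ with respect to $X$.
\item[(ii)] (Nadel's theorem for normal projective $\QQ$-Gorenstein varieties.) If $N$ is a Cartier divisor and $N-K_X-\Delta$ is ample, then $H^1(X,\cJ(\Delta)\otimes\cO_X(N))=0$.
\end{enumerate}
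\end{sit}

The next proof uses a logarithmic version of the fact that the partial derivatives of a function lie in its multiplier ideals with coefficient $<1$, which is due to Ein, Lazarsfeld, Smith and Varolin \cite{ELSV}.

\begin{eulerlemma}\label{lem:euler}
Let $U$ be a chart with Euler field $\theta$, and let $0\ne f\in A_{\le d}$. Then there exists $g\in A_{\le d}$ such that $b=\theta f-g$ is a section of $\cO_X((d-1)D)$ over $U$ and
\begin{equation}\label{eq:estimate}
w(b)\ \ge\ w(f)+r\,w(D)-a(w)
\end{equation}
for every divisorial valuation $w$ centered in $U$.
\end{eulerlemma}

\begin{proof}
Consider the effective $\QQ$-divisor $\Delta=\dv f+(d+r)D$. The ideal $\cJ=\cJ(c\Delta)$ is the same for all rational $c<1$ close enough to $1$. We view $\cF=\cJ\otimes\cO_X((d-1)D)$ as a sheaf of rational functions. By Lemma \ref{lem:canonical} the divisor
\[
(d-1)D-K_X-c\Delta\ \sim_\QQ\ (1-c)(d+r)D
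\]
is ample. Hence $H^1(X,\cF)=0$.

Letting $c\to1$ in \ref{sit:nadel}(i), we see that a regular function $\varphi$ on a smooth open set lies in $\cJ$ if and only if $w(\varphi)+a(w)+w(D)\ge w(\Delta)$ for all $w$ centered in this set. Equivalently, a section $b$ of $\cO_X((d-1)D)$ over a smooth open set lies in $\cF$ if and only if it satisfies \eqref{eq:estimate} there.

Cover $D$ by charts $U_1=U,U_2,\ldots,U_k$ with Euler fields $\theta_1=\theta,\theta_2,\ldots,\theta_k$. Put $U_0=Y$ and $\theta_0=0$. For $i\ne j$ the set $U_i\cap U_j$ is smooth. On this set $\theta_i-\theta_j=x\xi$, where $x$ is an equation of $D$ and $\xi$ is logarithmic; if $i$ or $j$ is zero, this holds because $x$ is a unit. So $\theta_if-\theta_jf=x\,\xi f$ is a section of $\cO_X((d-1)D)$. By Lemma \ref{lem:log}(a), and since $r\le1$, we have
\[
w(x\,\xi f)\ \ge\ w(D)+w(f)-a(w)\ \ge\ w(f)+r\,w(D)-a(w)
\]
for all $w$ centered in $U_i\cap U_j$. Thus $(\theta_if-\theta_jf)$ is a \v{C}ech cocycle with values in $\cF$. Write it as $(b_i-b_j)$ with $b_i\in\cF(U_i)$. The functions $\theta_if-b_i$ glue to a global section $g$ of $\cO_X(dD)$, and $\theta f-g=b_1$.
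\end{proof}

\subsection{The valuation of a $\Ga$-action}

Fix a nonzero homogeneous LND $\partial$ of $S$, and let $\nu=-\deg_\partial$. By \ref{sit:lnd} there is a homogeneous $h\in\ker\partial$ of positive degree such that
\[
\Spec S_h=Z\times\A^1\subset C\setminus\{\text{vertex}\},\qquad\nu=\ord_{Z\times\{\infty\}}.
\]
Let $N$ be the total space of $L$, with zero section $D$. Then $N\setminus D=C\setminus\{\text{vertex}\}$, and $C\cup N$ is the projective cone over $D$. Since $\nu$ takes negative values on $S$, its center $z$ on the projective cone lies in $D$. Put $m=\nu(D)>0$.

\begin{lemma}\label{lem:discr}
The log discrepancy of $\nu$ with respect to $(N,D)$ equals $rm-1$.
\end{lemma}

\begin{proof}
The classes $K_N+D$ and $D$ are the pullbacks to $N$ of $K_D$ and $L$, respectively. So there is a rational $q$-canonical form $\omega$ on $N$ with $\frac1q\dv\omega+D=-rD$. It has neither zeros nor poles on $Z\times\A^1$. Hence it is the product of a form on $Z$ and $(d\tau)^{\otimes q}$, where $\tau$ is the coordinate on $\A^1$. Thus $\omega$ has a pole of order $2q$ along $Z\times\{\infty\}$. The log discrepancy is therefore $1-2-\nu(-rD)=rm-1$.
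\end{proof}

Choose a chart $U\subset X$ containing $z$, and let $V=D\cap U$. The coordinate $x$ trivializes the conormal sheaf, so $N|_V=V\times\Spec\K[x]$. Taylor expansion with respect to $\partial/\partial x$ embeds $\cO(U)$ in $\cO(V)[[x]]$. Thus every section $f$ of $\cO_X(dD)$ over $U$ has an expansion
\begin{equation}\label{eq:expansion}
f=\sum_{i\le d}f_i,\quad f_i\in\cO(V)x^{-i},\qquad\text{and}\qquad\theta f=\sum_{i\le d}if_i.
\end{equation}
We regard $f_i$ as a homogeneous rational function of degree $i$ on $C$. If $f\in A_{\le d}$, then $f_d$ is the class of $f$ in $G_d\subset S_d$.

\begin{lemma}\label{lem:transplant}
The formula $w(f)=\min_i\nu(f_i)$ defines a divisorial valuation of $\K(X)$ with center $z$. It satisfies $w(D)=m$ and $a(w)=rm-1$.
\end{lemma}

\begin{proof}
The coordinates give \'etale maps of $U$ and of $V\times\A^1$ to $\A^n$. In their fiber product, the diagonal copy of $V$ is a connected component of the divisor $\{x=0\}$. Delete the other components of this divisor, and let $U'$ be the connected component of the rest that contains $V$. Both projections $U'\to U$ and $U'\to V\times\A^1$ are \'etale, and they are isomorphisms over $\{x=0\}$. So they identify the formal neighborhoods of $V$, and this identification is \eqref{eq:expansion}. They also identify the ideals containing a power of $x$, the prime divisors over $V$ on the normalized blowups of these ideals, and the log discrepancies of these divisors.

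By Zariski's lemma \cite[Lemma 2.45]{KM}, the divisor of $\nu$ appears on such a blowup of $V\times\A^1$. Let $w$ be the corresponding valuation of $\K(X)$. Then $w(D)=m$, and $a(w)=rm-1$ by Lemma \ref{lem:discr}. Since $m>0$, the value $w(f)$ equals the value of $\nu$ on any long enough partial sum of \eqref{eq:expansion}. As $\partial$ is homogeneous, the value of $\nu$ on a sum of homogeneous functions of distinct degrees is the least value of the summands.
\end{proof}

\subsection{The lifting theorem}

\begin{lemma}\label{lem:lift}
Every nonzero $s\in G_d$ is the class of some $f\in A_{\le d}$ with $w(f)=\nu(s)$.
\end{lemma}

\begin{proof}
For a lift $f\in A_{\le d}$ of $s$, the value $w(f)$ is an integer $\le\nu(s)$. The set $I(f)=\{i\mid\nu(f_i)=w(f)\}$ is finite and nonempty. Among the lifts with maximal $w(f)$, choose one for which $I(f)$ has the fewest elements. We claim that $I(f)=\{d\}$, which proves the lemma.

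Suppose that $I(f)$ contains some $j<d$. Take $g$ and $b=\theta f-g$ as in Euler Lemma \ref{lem:euler}. Then $b_d=0$, and $w(b)\ge w(f)+1$ by \eqref{eq:estimate} and Lemma \ref{lem:transplant}. Consider
\[
f'=\frac{g-jf}{d-j}\in A_{\le d},\qquad\text{so that}\qquad f'_i=\frac{(i-j)f_i-b_i}{d-j}.
\]
We have $f'_d=s$. Moreover, $\nu(f'_i)\ge w(f)$ for all $i$, with equality exactly for $i\in I(f)\setminus\{j\}$. So either $w(f')>w(f)$, or $w(f')=w(f)$ and $I(f')$ is smaller than $I(f)$. Both contradict the choice of $f$.
\end{proof}

\begin{theorem}\label{thm:lifting}
Let $(X,D)$ be an ample pair of dimension $n\ge3$ with $D$ smooth and $-K_D\equiv rL$, where $0<r\le1$. Then for every nonzero homogeneous LND $\partial$ of $S$ there exists a nonzero LND $\tilde\partial$ of $\cO(Y)$ such that, for every $j\ge0$, the leading forms with respect to $v$ of the elements of $\ker\tilde\partial^{\,j+1}$ span $G\cap\ker\partial^{\,j+1}$.
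\end{theorem}

\begin{proof}
Multiplying $\partial$ by a nonzero element of its kernel does not change $\nu$. So, by Lemma \ref{lem:GS}, we may assume that $\partial$ has degree $e\ge0$ and restricts to a nonzero LND of $G$. Let
\[
G^j=G\cap\ker\partial^{\,j+1},\qquad A^j=\{f\in A\mid w(f)\ge-j\},\qquad B=A^0.
\]
If $0\ne f\in A$ has leading form $\bar f\in G$, then $w(f)\le\nu(\bar f)\le0$. Hence $B$ is a subalgebra on whose nonzero elements $w$ vanishes, and the $A^j$ are $B$-modules. By the same inequality and Lemma \ref{lem:lift}, the leading forms of the elements of $A^j$ span $G^j$.

\smallskip

\noindent{\bf Claim.} \textit{The $B$-module $A^j$ has rank at most $j+1$.}

\smallskip

Let $\beta(d)=\dim(B\cap A_{\le d})=\dim G^0_{\le d}$. The map $\partial^i$ embeds $G^i/G^{i-1}$ in $G^0$ and raises degrees by $ie$. Therefore
\[
\dim(A^j\cap A_{\le d})=\dim G^j_{\le d}\le(j+1)\,\beta(d+je).
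\]
If $A^j\cap A_{\le c}$ contained $j+2$ elements linearly independent over $B$, then we would have
\[
(j+2)\,\beta(d)\le(j+1)\,\beta(d+c+je)\qquad\text{for all }d\ge0.
\]
Since $\beta(0)=1$, this forces exponential growth of $\beta$. But $\beta(d)\le\dim A_{\le d}$ is bounded by a polynomial in $d$. The claim follows.

\smallskip

The algebra $G$ has a homogeneous element of $\partial$-degree $1$. By Lemma \ref{lem:lift} there is $\tau\in A$ with $w(\tau)=-1$. The elements $1,\tau,\ldots,\tau^j$ of $A^j$ have distinct values, so they are linearly independent over $B$. By the Claim,
\[
B[\tau]\subset A\subset\Frac(B)[\tau].
\]
Since $A$ is finitely generated, there is $0\ne b\in B$ such that $\tilde\partial=b\,d/d\tau$ preserves $A$. This is a nonzero LND, and $\deg_{\tilde\partial}=\deg_\tau=-w$. Hence $\ker\tilde\partial^{\,j+1}=A^j$.
\end{proof}

Recall that $Y$ is \textit{generically flexible} if the group $\SAut(Y)$ generated by all $\Ga$-subgroups of $\Aut(Y)$ has an open orbit.

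\begin{corollary}\label{cor:flex}
In the setup of Theorem \ref{thm:lifting}, suppose that the $\Ga$-actions given by homogeneous LNDs generate a group with an open orbit on $C$. Then $Y$ is generically flexible.
\end{corollary}

\begin{proof}
The leading term of $\tilde\partial$ with respect to $v$ is nonzero and annihilates $G\cap\ker\partial$, which has transcendence degree $n-1$. So it is proportional to $\partial$ over $\K(C)$. Hence the leading form of a nonzero rational $\SAut(Y)$-invariant $f$ is annihilated by all homogeneous LNDs. Thus $v(f)=0$ and $\bar f=c\in\K$. Then $f-c$ is an invariant with $v(f-c)>0$, so $f=c$. The absence of non-constant rational invariants gives an open orbit, see \cite[Proposition 5.1]{AFKKZ}.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{intro-main}]
The implication (a)$\Rightarrow$(b) is Theorem \ref{thm:ext} applied to $(X',D')=(X,D)$.

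Assume (b). Then every automorphism of $A$ preserves $v$. Suppose that $A$ has a nonzero LND $\partial$. Take a non-constant $h\in\ker\partial$ and an element $\tau$ with $\deg_\partial\tau=1$. The automorphism $\exp(h^j\partial)$ sends $\tau$ to $\tau+h^j\partial\tau$, and the pole order of this function along $D$ grows with $j$. This contradiction shows that $Y$ is rigid. Since $D$ is ample, $\Aut(X,D)$ is a linear algebraic group. It has no $\Ga$-subgroup, so its identity component is a torus. Now (c) follows from Proposition \ref{prop:torus}.

Assume (c). Being divisible, a $\Ga$-subgroup lies in every subgroup of finite index. So it can only exist if $Y\cong C$, and then it acts by a character on each $S_d$. Since $\Ga$ has no nontrivial algebraic character, we get (d).

Finally, let $n\ge3$ and $-K_D\equiv rL$ with $r\le1$, and suppose that (a) fails. Then $D$ is ruled, so $K_D$ is not nef and $r>0$. The algebra $S$ has a nonzero homogeneous LND. By Theorem \ref{thm:lifting}, $Y$ is not rigid.
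\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-threefolds}]
(a) The pair $(X,D)$ is ample, and $-K_X\equiv(1+r)D$ for some $r\in\QQ$. So $-K_D\equiv rL$. If $r\le0$, then $D$ is not ruled. If $r>0$, then $D$ is a del Pezzo surface, and it contains an anticanonical polar cylinder if and only if $K_D^2\ge4$, see \cite[Corollary 1.8]{CPW}. Thus $C$ is rigid unless $D$ is a del Pezzo surface of degree $\ge4$.

Suppose that $C$ is rigid. A smooth cone is an affine space, so $C$ is singular and $Y\not\cong C$. By Theorem \ref{intro-main}, the group $\Aut(Y)=\Aut(X,D)$ is finite.

Suppose that $C$ is not rigid. If $r\le1$, then $Y$ is not rigid by Theorem \ref{intro-main}. If $r>1$, then $X$ has Fano index $\ge3$. By the Kobayashi--Ochiai theorem $X$ is $\PP^3$ or a quadric, and $D$ is a hyperplane section. So $Y$ is $\A^3$ or ${\rm SL}_2$, which are not rigid either. In both cases $\Aut(Y)$ contains the infinite-dimensional group $\exp((\ker\partial)\partial)$, where $\partial\ne0$ is an LND.

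(b) The surface $D$ avoids the singular points of $\PP$, and $L$ is a positive multiple of $-K_D$. So the `if' part follows from Theorem \ref{thm:duval}. The `only if' part is \cite[Corollary 4.10]{CDP}.
\end{proof}

\begin{example}\label{exa:cubic}
The lifting theorem can be used to prove that a cone is rigid. Let $D=\{f=0\}\subset\PP^3$ be a smooth cubic surface. It is a hyperplane section of the smooth cubic threefold $X=\{f=x_4^3\}\subset\PP^4$, and here $r=1$. If $Y$ were not rigid, then $X$ would be birational to $Z\times\PP^1$, with a unirational, hence rational, surface $Z$. This contradicts the irrationality of $X$, proved by Clemens and Griffiths \cite{CG}. So $C$ is rigid by Theorem \ref{intro-main}. This gives a new proof of the main result of \cite{CPW}.
\end{example}

\begin{example}\label{exa:mukai}
Let $X$ be a smooth Fano--Mukai fourfold of genus $9$ or $10$ and of Picard number one. Let $D\in|-\frac12K_X|$ be smooth. By a theorem of Virin \cite{Vi}, every prime Fano threefold of genus $9$ or $10$ contains a cylinder. Since $D$ has Picard number one, after shrinking the base this cylinder is polar. Hence $X\setminus D$ carries an effective $\Ga$-action, for every such $D$.
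\end{example}

\begin{example}\label{exa:node}
The equivalence in Theorem \ref{intro-main} does not extend to Du Val boundaries. Let $X\subset\PP^4$ be a smooth cubic threefold, and let $D$ be its tangent hyperplane section at a general point. Then $D$ has a single node, and $r=1$. In suitable coordinates
\[
Y=\{x_0^2+x_0\,Q(x_1,x_2,x_3)+P(x_1,x_2,x_3)=0\}\subset\A^4,
\]
where $\deg Q=2$ and $\deg P=3$. As in Example \ref{exa:cubic}, $Y$ is rigid. However, the involution $x_0\mapsto-x_0-Q$ does not preserve $A_{\le1}$, so it does not extend to $X$. Thus (d) holds and (b) fails. By Theorem \ref{thm:duval}, (a) fails as well.
\end{example}

\section{Appendix: Degenerations of polarized varieties}\label{app}

Matsusaka and Mumford \cite{MM} proved that an isomorphism between the generic fibers of two smooth polarized families specializes, provided that one of the special fibers is not ruled. Lemma \ref{lem:log} gives the following stronger form in characteristic zero.

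\begin{theorem}\label{thm:MM}
Let $T$ be a smooth curve with a point $0$. Let $\cX$ and $\cX'$ be flat projective families over $T$ of positive relative dimension, with relatively ample line bundles $\cL$ and $\cL'$. Suppose that the fiber $X_0$ is a smooth variety, and that the fiber $X'_0$ is a normal variety with no $\cL'|_{X_0'}$-polar cylinder. Then every isomorphism between the polarized generic fibers extends to an isomorphism $\cX\cong\cX'$ over a neighborhood of $0$.
\end{theorem}

\begin{proof}
We work over $\cO_{T,0}$, with uniformizer $t$. Let $R=\bigoplus_dH^0(\cX,\cL^d)$, and define $R'$ likewise. The given isomorphism identifies $R[1/t]$ and $R'[1/t]$ with one graded domain $A$. The algebra $R'/tR'$ embeds in the section ring of $X'_0$ and agrees with it in large degrees. So it is a finitely generated domain with rigid normalization, hence is rigid. Let $w$ be the $t$-adic valuation of $R'$. It restricts to $w_0=\ord_{X'_0}$ on $\K(\cX)=\K(\cX')$, and
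\[
\gr_wA=(R'/tR')[\bar t^{\pm1}].
\]
This algebra is rigid. Indeed, a homogeneous LND of it annihilates $\bar t$, and so is a power of $\bar t$ times an LND of $R'/tR'$.

Let $z\in X_0$ be the center of $w_0$ on $\cX$, and let $s$ be a local generator of $\cL$ at $z$. Inverting in $A$ the homogeneous elements of $R$ that do not vanish at $z$, we obtain $\cO_{\cX,z}[1/t][s^{\pm1}]$. The value of $w$ on a sum of homogeneous elements of distinct degrees is the least value of the summands. Hence the Laurent polynomial ring
\[
\gr_{w_0}\big(\cO_{\cX,z}[1/t]\big)[\bar s^{\pm1}]
\]
is a localization of $\gr_wA$, and so is rigid. Then so is its ring of coefficients. By Lemma \ref{lem:log} applied to $(\cX,X_0)$, we get $w_0=\ord_{X_0}$.

Multiplying the identification of the line bundles by a power of $t$, we may assume that $w(s)=0$. Then $w$ is also the $t$-adic valuation of $R$. Thus $R=\{f\in A\mid w(f)\ge0\}=R'$, and the assertion follows.
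\end{proof}

\end{document}
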